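\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}

\begin{document}

\title[Boundary rigidity from a small aperture]{Stable Boundary Rigidity\\ from an Arbitrarily Small Aperture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary rigidity problem when distances are measured only from an arbitrarily small piece of the boundary, or in an arbitrarily narrow cone of directions. The linearization of this problem satisfies no H\"older estimate. We prove that the nonlinear problem is nevertheless H\"older stable at metrics of constant curvature, in every dimension and with the optimal exponent $1/2$. We also show that the invisible directions of a small, nonflat, compactly supported perturbation of the Euclidean metric lie in finitely many hypersurfaces. Finally, a nearly flat torus is flat as soon as its stable norm is Euclidean on a given open cone.
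\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the recovery of a Riemannian metric from incomplete travel time data. Given a metric $g$ on a compact domain $M\subset\R^n$, $n\ge2$, we suppose that the distance $d_g$ is known only for a small family of pairs of boundary points. We ask how accurately these data determine $g$, up to diffeomorphisms fixing $\partial M$.

When all pairs are available, this is the boundary rigidity problem of Michel \cite{Mi}. Rigidity holds for Euclidean domains \cite{Gr1}, for metrics close to them \cite{BI} and for simple surfaces \cite{PU}. H\"older stability holds near generic simple metrics \cite{SU1}. For incomplete data, Stefanov and Uhlmann \cite{SU2} prove local rigidity near generic metrics, provided that the conormal bundles of the measured geodesics cover $T^*M$. For $n\ge3$, Stefanov, Uhlmann and Vasy \cite{SUV1,SUV2} recover the metric near a convex boundary point from short geodesics in all the tangent directions, and again every covector there is conormal to a measured geodesic. For surfaces, further uniqueness results with partial data have recently appeared in \cite{LG}.

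The conormal condition fails in the most basic experiments, for instance when all the sources lie in a small patch of the boundary. The linearized problem is then one of limited angle tomography, which is severely ill-posed, see \cite{Na}. The usual passage from the linear to the nonlinear problem therefore breaks down. We consider the following questions.
\begin{itemize}
\item Can a metric be identified in a stable way when the conormal condition fails?
\item In how many directions can a nonflat metric look Euclidean?
\end{itemize}
It turns out that the oscillations missed by the linearization are detected by the quadratic part of the data, in which they cannot cancel each other.

We now fix the setting. Let $M\subset\R^n$ be a convex body whose boundary is smooth and has positive definite second fundamental form. Let $k\in\R$ be such that $1+k|x|^2>0$ on $M$, and set
\begin{equation}\label{g0}
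g_0(q,q)=\frac{|q|^2+k|x\wedge q|^2}{(1+k|x|^2)^2},\qquad q\in T_xM .
\end{equation}
This is the projective model of the space of constant curvature $k$. Every compact strictly convex domain in Euclidean space, in hyperbolic space or in an open hemisphere is of this form. We call $\mathcal D\subset\partial M\times\partial M$ an {\em aperture} in either of the following cases:
\begin{itemize}
\item[(a)] $\mathcal D=\Gamma\times\partial M$, with $\Gamma\subset\partial M$ open and nonempty;
\item[(b)] $\mathcal D$ consists of the pairs $x\ne x'$ such that $x'-x$ lies in a given nonempty open cone.
\end{itemize}
The discrepancy of the data is
\[
\delta(g)=\sup_{\mathcal D}|d_g-d_{g_0}| .
\]

\begin{theorem}\label{t:stab}
Let $\mathcal D$ be an aperture and let $m\ge m_0$, where $m_0$ depends only on $n$. There exist $\eps_0,C>0$ with the following property. For every smooth metric $g$ on $M$ with $\|g-g_0\|_{C^m}\le\eps_0$ there is a $C^{m-1}$ diffeomorphism $\Phi$ of $M$, equal to the identity on $\partial M$, such that $\|\Phi^*g-g_0\|_{C^{m-2}}\le1$ and
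\begin{equation}\label{main}
\|\Phi^*g-g_0\|_{L^2(M)}\le C\,\delta(g)^{1/2}.
\end{equation}
In particular, if $d_g=d_{g_0}$ on $\mathcal D$, then $g$ is isometric to $g_0$.
\end{theorem}

The metric $g$ need not be conformal to $g_0$, nor agree with it near $\partial M$. By interpolation, for any $\vartheta<1/2$ and $m$ large enough the sectional curvatures of $g$ satisfy
\begin{equation}\label{curv}
\sup|\sec_g-k|\le C\,\delta(g)^{\vartheta}.
\end{equation}
In Section \ref{s:ex} we show that \eqref{curv} fails for $\vartheta>1/2$, and that its linearized version fails for every $\vartheta>0$.

Our second result concerns metrics $g$ on $\R^n$ which agree with the Euclidean metric $g_e$ outside the unit ball. A direction $\omega\in S^{n-1}$ is {\em invisible} if every geodesic which enters the ball with velocity $\omega$ leaves it along the same oriented line. A related object is the distance from a plane front,
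\[
d_\omega(x)={\rm dist}_g\big(x,\{z\cdot\omega\le-3\}\big)-3,\qquad x\cdot\omega>-3 .
\]
Its points of nondifferentiability are called {\em singular}. If all directions are invisible, or if there are no conjugate points, then $g$ is flat, see \cite{Gr1,Cr}. On the other hand, Bialy \cite{Bi} constructed nonflat metrics with $n(n+1)/2$ invisible directions, which raises the question of how large the set of such directions can be. We determine its largest possible dimension near $g_e$.

\begin{theorem}\label{t:inv}
There exists $\eps_n>0$ with the following property. Let $g$ be a smooth nonflat metric on $\R^n$, equal to $g_e$ outside the unit ball, with $\|g-g_e\|_{C^2}\le\eps_n$. Then, for every $\omega$ outside a finite union of smooth hypersurfaces of $S^{n-1}$, the direction $\omega$ is not invisible and $d_\omega$ has a singular point.
\end{theorem}

An exceptional hypersurface can occur. If $\psi-1$ is small, nonzero and supported in the unit ball, then $dx_1^2+\dots+dx_{n-1}^2+\psi(x)\,dx_n^2$ is not flat. Yet every $\omega\perp e_n$ is invisible and has $d_\omega(x)=x\cdot\omega$.

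All our results are local, and they compare $g$ with a metric of constant curvature. We make no claim about large perturbations or about pairs of arbitrary metrics.

Several of our tools are borrowed. The combination of a solenoidal gauge with interpolation follows \cite{CDS,SU1}. The projective invariance of ray transforms is classical, see \cite{GGG}. The description of a second order correction by a microlocal defect measure comes from Tartar's small amplitude homogenization \cite{Ta}.

In Section 2 we collect these tools. In Section 3 we expand the distance to second order along a chord. Theorem \ref{t:stab} is proved in Section 4, and its sharpness in Section 5. Section 6 contains the proof of Theorem \ref{t:inv}, and Section 7 applies the same argument to the stable norm of a torus.

\section{Preliminaries}

We write $x=(t,y)\in\R\times\R^{n-1}$. The metric \eqref{g0} is defined near $M$, and its geodesics are straight segments without conjugate points. Moreover,
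\begin{equation}\label{fact}
g_0(q,q)=\rho(x)^2\kappa(x,q)^2,\qquad \kappa(x+sq,q)=\kappa(x,q),
\end{equation}
where $\rho>0$, and $\kappa>0$ is a function of the bivector $(1,x)\wedge(0,q)$, homogeneous of degree one. A projective map acts on this bivector by a fixed linear map times a function of $x$. Hence these properties of $g_0$, as well as our assumptions on $M$, are preserved by projective maps which are regular on $M$. We use no other property of $g_0$.

\begin{lemma}\label{l:proj}
After a projective change of coordinates, $|d_g-d_{g_0}|\le\delta(g)$ at the endpoints of every chord of $M$ parallel to a vector $(1,p)$ with $|p|\le3$.
\end{lemma}

\begin{proof}
In case (b) a linear map suffices. In case (a), let $z_0\in\Gamma$ and let $\nu$ be the outer normal of $M$. If a half-line from $z\notin M$ first meets $M$ at $x$, then $(z-x)\cdot\nu(x)\ge0$. By strict convexity, this forces $x\in\Gamma$ when $z$ is close to $z_0$. For small $s>0$, consider the hyperplane through $z_1=z_0+s\nu(z_0)$ orthogonal to $\nu(z_0)$. It misses $M$, and we send it to infinity. The lines through its points near $z_1$ become all the lines with directions in an open cone, and we are in case (b).
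\end{proof}

We use these coordinates in the proof of Theorem \ref{t:stab}, and from now on we write $q=(1,p)$.

Let $d^s$ and $d^s_{g_0}$ be the symmetrized covariant derivatives of $1$-forms for $g_e$ and $g_0$. Along a chord, $g_0$-arc length is $\rho\kappa\,dt$. Differentiating the function $\rho\,U(q/\rho\kappa)=U(q)/\kappa$ with respect to arc length, we find
\begin{equation}\label{killing}
d^s_{g_0}(\rho\, U)=\rho\,d^sU .
\end{equation}
A symmetric tensor $h\in L^2(M)$ is {\em solenoidal} if it is orthogonal, in $L^2(M,g_0)$, to $d^s_{g_0}U$ for every $U\in H^1_0(M)$. The next statement is contained in \cite[Theorem 2.1]{CDS}.

\begin{theorem}\label{t:slice}
Let $m\ge3$ and $\eps_1>0$. If $g$ is sufficiently close to $g_0$ in $C^m$, there is a $C^{m-1}$ diffeomorphism $\Phi$ of $M$, equal to the identity on $\partial M$, such that $h=\Phi^*g-g_0$ is solenoidal and $\|h\|_{C^{m-2}}\le\eps_1$.
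\end{theorem}

Given $\theta\in S^{n-1}$, any complex symmetric matrix $F$ decomposes uniquely as
\begin{equation}\label{dec}
F=F^s+\theta\otimes u+u\otimes\theta,\qquad F^s\theta=0 .
\end{equation}
For a symmetric tensor $f\in L^2(\R^n)$ we define $f^s$ by applying \eqref{dec} to the Fourier transform $\hat f(\xi)$, with $\theta=\xi/|\xi|$. Functions of $\theta$ are regarded as functions of $\xi$, and $b(D)$ is the Fourier multiplier with symbol $b$.

\begin{lemma}\label{l:korn}
Let $h$ be solenoidal and let $f=h/\rho$, extended by zero outside $M$. Then $\|f\|_{L^2}\le C\|f^s\|_{L^2(\R^n)}$.
\end{lemma}

\begin{proof}
We have $f-f^s=d^sU$ with $U\in H^1_{loc}(\R^n)$. Fix an open ball $\Omega\supset M$. On the connected set $\Omega\setminus M$ we have $d^sU=-f^s$. By Korn's inequality, after subtracting an infinitesimal rigid motion, $\|U\|_{H^1(\Omega\setminus M)}\le C\|f^s\|_{L^2}$. Extend $U|_{\Omega\setminus M}$ to $U_1\in H^1(\Omega)$ with a bound of the same kind. Then $U_0=U-U_1\in H^1_0(M)$ and $\|f-d^sU_0\|_{L^2(M)}\le C\|f^s\|_{L^2}$. By \eqref{killing}, $h$ is orthogonal to $\rho\,d^sU_0$. So $\|h\|\le\|h-\rho\,d^sU_0\|$ in $L^2(M,g_0)$, and the assertion follows.
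\end{proof}

We also need the defect measures of G\'erard \cite{Ge} and Tartar \cite{Ta}. The form below follows from the usual matrix-valued one by diagonalizing its density.

\begin{theorem}\label{t:H}
Let $F_j$ be symmetric tensors supported in $M$, with $F_j\rightharpoonup0$ in $L^2$. There are a subsequence and a finite positive measure $\mu$ on the triples $(x,\theta,F)$, where $x\in M$, $\theta\in S^{n-1}$ and $F$ is a complex symmetric matrix of norm one, such that
\[
\int_{\R^n} H_x\big(b(D)F_j\big)\,dx\longrightarrow\int H_x\big(b(\theta)F\big)\,d\mu
\]
for every smooth family $b(\theta)$ of linear maps and every continuous, compactly supported family $H_x$ of Hermitian quadratic forms.
\end{theorem}

Notice that, for such a sequence, $\hat F_j\to0$ locally uniformly. Hence $b(D)F_j\to0$ in $L^2(\R^n)$ whenever the symbol $b$ is bounded and tends to zero at infinity.

\section{Properties of the distance along a chord}

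Let $g=g_0+h$ and $f=h/\rho$, and assume that $\eta:=\|f\|_{C^2(M)}$ is small. Consider a chord $t\mapsto(t,y+tp)$, $t\in J=[t_-,t_+]$, where $|p|\le3$ and $l:=t_+-t_->0$. In this section integrals are taken over $J$ unless otherwise stated, and constants do not depend on the chord.

By \eqref{fact}, the length element $g(q,q)^{1/2}$ is equal to $L_0+L_1-L_2+O(\eta^3)$, where
\[
L_0=\rho\kappa,\qquad L_1=\frac{f(q,q)}{2\kappa},\qquad L_2=\frac{f(q,q)^2}{8\rho\kappa^3}
\]
are functions of $(x,p)$. The second variation of $\int L_0\,dt$ has the form
\[
\mathcal I(w,w)=\int\big(A\dot w\cdot\dot w+2Ew\cdot\dot w+Gw\cdot w\big)\,dt,\qquad w\in H^1_0(J;\R^{n-1}),
\]
with smooth coefficients and $A=\partial_p^2L_0>0$. Since there are no conjugate points, $\mathcal I(w,w)\ge c\|\dot w\|_{L^2}^2$. For $P\in L^2(J;\R^{n-1})$ we set
\[
\mathcal N(P)=-\min_w\Big\{\frac12\,\mathcal I(w,w)+\int P\cdot\dot w\,dt\Big\}.
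\]
Then $\mathcal N^{1/2}$ is a seminorm, and $\mathcal N(P)\le C\|P\|_{L^2}^2$.

\begin{proposition}\label{p:exp}
Let $P$ be the difference between $\partial_pL_1$ and any primitive of $\partial_yL_1$ along the chord. At the endpoints of the chord we have
\begin{equation}\label{exp}
\kappa\,(d_g-d_{g_0})=\frac12\int f(q,q)\,dt-Q(y,p)+O(\eta^3),
\end{equation}
where
\begin{equation}\label{Q}
0\le Q(y,p):=\kappa\Big(\int L_2\,dt+\mathcal N(P)\Big)\le C\eta^2l .
\end{equation}
\end{proposition}

\begin{proof}
Adding a constant to $P$ does not change $\mathcal N(P)$. We may thus assume $|P|\le C\eta$, and \eqref{Q} follows.

Extend $h$ to a slightly larger parallel body $M'$, with $\|h\|_{C^2}\le C\eta$. The geodesics of $g$ have Euclidean curvature $O(\eta)$. Hence a shortest path in $M'$ between the endpoints is a geodesic. It does not leave $M$, because at its farthest point from $M$ its curvature would be bounded from below. Therefore $d_g$ can be computed in $M'$. The curvature bound also shows that this path has the form $(t,y+tp+w(t))$, with $w(t_\pm)=0$ and $|\dot w|\le C\eta$. By Taylor's formula, any curve of this form has length
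\[
d_{g_0}+\int(L_1-L_2)\,dt+\frac12\,\mathcal I(w,w)+\int P\cdot\dot w\,dt+O(\eta^3).
\]
This gives one inequality in \eqref{exp}. For the other, it suffices to check that the minimizer $w$ in the definition of $\mathcal N(P)$ satisfies $|\dot w|\le C\eta$. By coercivity, $\|\dot w\|_{L^2}\le C\eta\sqrt l$. The Euler equation then gives $A\dot w={\rm const}+O(\eta)$, and the constant is $O(\eta)$ by the same $L^2$ bound.
\end{proof}

The next lemma shows that $\mathcal N$ is almost local on oscillating functions.

\begin{lemma}\label{l:loc}
Let $\|P\|_*=\max_{t\in J}|\int_{t_-}^tP|$. Then
\[
\Big|\mathcal N(P)-\frac12\int A^{-1}P\cdot P\,dt\Big|\le Cl^{-1/2}\|P\|_*\|P\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Define $w_0\in H^1_0$ by $\dot w_0=-A^{-1}P+c$, for a suitable constant vector $c$. An integration by parts gives $|c|\le C\|P\|_*/l$ and $|w_0|\le C\|P\|_*$. Since $\|P\|_*\le\sqrt l\,\|P\|_{L^2}$, we also have $\|\dot w_0\|_{L^2}\le C\|P\|_{L^2}$. For every $w\in H^1_0$,
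\begin{align*}
\mathcal I(w_0,w)+\int P\cdot\dot w\,dt
&=\int\Big((Ac+Ew_0)\cdot\dot w-\frac{d}{dt}(Ew)\cdot w_0+Gw_0\cdot w\Big)dt\\
&=O\big(l^{-1/2}\|P\|_*\|\dot w\|_{L^2}\big).
\end{align*}
By coercivity, the value of the functional at $w_0$ exceeds its minimum by at most $C\|P\|_*^2/l$. Taking $w=w_0$, we see that this value equals $\frac12\int P\cdot\dot w_0$, and hence $-\frac12\int A^{-1}P\cdot P$, up to an error of the stated size.
\end{proof}

We finally put $P$ in a more convenient form. With $f$ extended by zero, set
\begin{equation}\label{V}
V(x)=\frac12\int_{-\infty}^0f(q,q)(x+sq)\,ds,\qquad B=fq-DV .
\end{equation}
For a covector $X$ with $y$-components $X'$, let
\[
\Lambda X=\kappa^{-1}X'-\kappa^{-2}X(q)\,\partial_p\kappa .
\]

\begin{lemma}\label{l:alg}
In Proposition \ref{p:exp} we may take
\begin{equation}\label{P}
P=\Lambda B+\kappa^{-2}V\partial_y\kappa,\qquad\text{and we have}\qquad L_2=\frac{B(q)^2}{2\rho\kappa^3}.
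\end{equation}
Moreover, for every covector $X$,
\begin{equation}\label{alg}
\kappa\Big(\frac{X(q)^2}{\rho\kappa^3}+A^{-1}\Lambda X\cdot\Lambda X\Big)=\rho\,|X|^2_{g_0}.
\end{equation}
\end{lemma}

\begin{proof}
We have $q\cdot DV=\frac12f(q,q)=B(q)$, and $\kappa$, $\partial_y\kappa$ are constant along the chord. Thus $\partial_y(V/\kappa)$ is a primitive of $\partial_yL_1$, which gives \eqref{P}.

Next, $\kappa^{-1}\partial_p\kappa=L_0^{-2}(g_0q)'$. So $\kappa\Lambda X=(X^\perp)'$, where $X^\perp=X-L_0^{-2}X(q)\,g_0q$ annihilates $q$. Also, $L_0\,Az\cdot z$ is the squared $g_0$-norm of the component of $(0,z)$ orthogonal to $q$. Therefore $A^{-1}\Lambda X\cdot\Lambda X=\kappa^{-2}L_0|X^\perp|^2_{g_0}$. Since $|X|_{g_0}^2=|X^\perp|_{g_0}^2+L_0^{-2}X(q)^2$, we obtain \eqref{alg}.
\end{proof}

\section{Proof of Theorem \ref{t:stab}}

We begin with the positivity property on which the proof rests. It is in the spirit of Pringsheim's theorem on power series with positive coefficients. For a quadratic form $R$, we write $R(\cdot,\cdot)$ for the associated bilinear form.

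\begin{lemma}\label{l:pos}
Let $\nu$ be a finite positive measure on a bounded set of triples $(c,e,R)$, where $c,e\in\R^{n-1}$ and $R$ is a complex quadratic form on $\R^{n-1}$. Set $\ell=1-c\cdot p$. If
\[
p\longmapsto\int\frac{|R(p-\ell e)|^2}{\ell^2}\,d\nu
\]
is a polynomial of degree at most two near $p=0$, then $R=0$ $\nu$-almost everywhere.
\end{lemma}

\begin{proof}
Up to a polynomial of degree at most two, the integrand is
\[
\ell^{-2}|R(p)|^2-4\ell^{-1}\,{\rm Re}\big(R(p)\overline{R(p,e)}\big).
\]
For $N\ge0$, its homogeneous part of degree $N+4$ is
\[
\Psi_N=(c\cdot p)^N\Big((N+1)|R(p)|^2-4(c\cdot p)\,{\rm Re}\big(R(p)\overline{R(p,e)}\big)\Big).
\]
Let $\E$ denote the mean with respect to the standard Gaussian measure in $p$. By assumption, $\int\E\Psi_N\,d\nu=0$ for every $N\ge0$.

\smallskip
{\bf Claim:} There is an even $N>0$ such that $\E\Psi_N>0$ whenever $c\ne0$ and $R\ne0$.

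\noindent{\it Proof of the claim:} After a rotation, $c\cdot p=|c|p_1$. Write $p=(p_1,p'')$ and
\[
R(p)=R_0p_1^2+2p_1R_1\cdot p''+R_2(p'').
\]
Let $\E_N$ be the mean for the probability measure proportional to $p_1^Ne^{-|p|^2/2}dp$, and let $K=N+1$. Then $\E_Np_1^2=K$ and $\E_Np_1^4=K(K+2)$. Hence
\begin{align*}
\E_N|R(p)|^2&=|KR_0+{\rm tr}\,R_2|^2+2K|R_0|^2+4K|R_1|^2+2|R_2|^2\\
&\ge c_n\big(K^2|R_0|^2+K|R_1|^2+|R_2|^2\big),
\end{align*}
with $c_n>0$ depending only on $n$. Since $e$ is bounded,
\[
\E_N\,p_1^2|R(p,e)|^2\le C\big(K^2|R_0|^2+K^2|R_1|^2+K|R_2|^2\big)\le CK\,\E_N|R(p)|^2 .
\]
By the Cauchy--Schwarz inequality,
\[
\E\Psi_N\ge(K-C\sqrt K)\,\E\big((c\cdot p)^N|R(p)|^2\big),
\]
with $C$ independent of $N$ and of the triple. The claim follows for $N$ large.

\smallskip
For this $N$, $\Psi_N$ vanishes when $c=0$ or $R=0$. By the claim, one of these two alternatives holds almost everywhere. Then $\Psi_0=|R(p)|^2$ almost everywhere, and the case $N=0$ gives $R=0$.
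\end{proof}

\noindent{\em Proof of Theorem \ref{t:stab}.}
By Theorem \ref{t:slice}, it suffices to prove $\|h\|_{L^2}^2\le C\delta(g_0+h)$ for solenoidal tensors $h$ which are small in $C^{m-2}$. Suppose that this is false. Then there are solenoidal $h_j=\rho f_j\ne0$, tending to zero in $C^{m-2}$, such that
\[
\delta(g_0+h_j)=o(\eps_j^2),\qquad\text{where }\eps_j:=\|f_j\|_{L^2}.
\]
We extend $f_j$ by zero, set $\eta_j=\|f_j\|_{C^2(M)}$, and mostly omit the index $j$. Sobolev embedding and interpolation give $c\,\eps\le\eta\le C\eps^{1-(n+3)/(m-2)}$. We fix $\gamma=1/(200n)$ and choose $m_0$ so large that
\begin{equation}\label{room}
\eta^{1+\gamma}=o(\eps).
\end{equation}
Extension by zero is bounded on $H^{1/4}$, so $\|f\|_{H^{1/4}(\R^n)}\le C\eta$.

\medskip\noindent{\em Step 1: the frequencies seen by the linearization.}
By Lemma \ref{l:proj} and Proposition \ref{p:exp},
\begin{equation}\label{lin}
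\int f(q,q)(t,y+tp)\,dt=O(\eta^2)\qquad\text{for all $y$ and all $|p|\le3$.}
\end{equation}
Hence $\hat f(\xi)(q,q)=O(\eta^2)$ whenever $\xi\cdot q=0$ and $|p|\le3$. Write $\theta=\xi/|\xi|=(\tau,\zeta)$. If $|\tau|\le2|\zeta|$, the admissible $p$ include all the points $-\tau\zeta/|\zeta|^2+p'$ with $p'\perp\zeta$ and $|p'|\le2$. The values at the corresponding vectors $q$ control any quadratic form on $\theta^\perp$, uniformly in $\theta$. Therefore $|\widehat{f^s}(\xi)|\le C\eta^2$ for $|\tau|\le2|\zeta|$.

Let $\chi(\theta)$ be smooth and even, with $\chi=1$ for $|\tau|\ge2|\zeta|$ and $\chi=0$ for $|\tau|\le\frac32|\zeta|$. We use the last bound for $|\xi|\le\eta^{-1/n}$, and the $H^{1/4}$ bound for the remaining frequencies. This gives
\begin{equation}\label{vis}
\|(1-\chi)(D)f^s\|_{L^2}\le C\big(\eta^{3/2}+\eta^{1+1/(4n)}\big)\le C\eta^{1+50\gamma}=o(\eps).
\end{equation}

Set $F_j=f_j/\eps_j$. Along a subsequence, $F_j\rightharpoonup F_\infty$ in $L^2$. By \eqref{vis}, the entire function $|\xi|^4\widehat{F_\infty^s}(\xi)$ vanishes on an open cone, so $F_\infty^s=0$. As $\rho F_\infty$ is solenoidal, Lemma \ref{l:korn} gives $F_\infty=0$. Let $\mu$ be the measure provided by Theorem \ref{t:H}. Then
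\begin{equation}\label{mu}
(1-\chi)F^s=0\quad\mu\text{-a.e.},\qquad\qquad\int|F^s|^2\,d\mu>0 .
\end{equation}
The first property follows from \eqref{vis}. The second holds because, by Lemma \ref{l:korn},
\[
c\le\|F_j^s\|^2_{L^2(\R^n)}=\langle F_j^s,F_j\rangle\le\|F_j^s\|_{L^2(M)}.
\]

\medskip\noindent{\em Step 2: approximation of $B$ by a Fourier multiplier.}
Fix $p$ with $|p|<1$, so that $\theta\cdot q\ne0$ on the support of $\chi$. In the notation \eqref{dec}, define the smooth symbols
\begin{align*}
s_p(\theta)F&=\chi\,\frac{F^s(q,q)}{2\,\theta\cdot q}+u\cdot q,\\
b_p(\theta)F&=Fq-(s_pF)\,\theta-(1-\chi)F^sq
=\chi\Big(F^sq-\frac{F^s(q,q)}{2\,\theta\cdot q}\,\theta\Big)+(\theta\cdot q)\,u .
\end{align*}
Observe that $b_p/(\theta\cdot q)$ is smooth as well. Let $\beta(\xi)$ be smooth and radial, equal to $0$ near the origin and to $1$ for $|\xi|\ge1$. We set $\tilde B=(\beta b_p)(D)f$, so that $\|\tilde B\|_{L^2}\le C\eps$.

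Let $M_r$ be the union of the chords parallel to $q$ with $l\ge r$, and let $r_j=\eta_j^{2\gamma}$. Let $\Omega\supset M$ be an open ball.

\smallskip
{\bf Claim:} The functions in \eqref{V} satisfy
\begin{equation}\label{claim}
\|V\|_{L^2(M)}+\|B-\tilde B\|_{L^2(M_{r_j})}+\|\tilde B\|_{L^2(\Omega\setminus M)}=o(\eps).
\end{equation}

\noindent{\it Proof of the claim:} Define $V_1$ by $\hat V_1=\beta s_p\hat f/(i|\xi|)$. By \eqref{vis} and the remark after Theorem \ref{t:H},
\begin{equation}\label{V1}
\|V_1\|_{L^2}+\|fq-DV_1-\tilde B\|_{L^2}=o(\eps).
\end{equation}
Moreover, $q\cdot D(V-V_1)=E_1+E_2$, where
\[
E_1=\tfrac12(1-\beta)(D)f(q,q),\qquad E_2=\tfrac12\big(\beta(1-\chi)\big)(D)f^s(q,q).
\]
Fix a hyperplane $\{t=t_0\}$ with $t_0<\min_{\overline\Omega}t$, and let $x_-$ be its intersection with the line $x+\R q$. Since $V(x_-)=0$, on $\Omega$ we have $V=V_1+\mathcal Kf+V_2$, where
\[
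\mathcal Kf(x)=-V_1(x_-)+\int_{x_-}^xE_1\,dt,\qquad V_2(x)=\int_{x_-}^xE_2\,dt .
\]
The kernel of $f\mapsto V_1$ is smooth off the diagonal, so $\mathcal K$ has a smooth kernel on $\overline\Omega\times M$. Since $F_j\rightharpoonup0$, it follows that $\|\mathcal Kf\|_{C^2(\overline\Omega)}=o(\eps)$. In addition,
\begin{equation}\label{two}
\|V_2\|_{L^2(\Omega)}\le C\eta^{1+50\gamma},\qquad\|V_1+\mathcal Kf\|_{H^{5/4}(\Omega)}\le C\eta .
\end{equation}
This already bounds the first term in \eqref{claim}. For the other two we use the inequality
\begin{equation}\label{interp}
\|v\|_{H^1}\le C\|v\|_{L^2}^{1/5}\|v\|_{H^{5/4}}^{4/5}.
\end{equation}

Since $l$ is a concave function of $y$, the sets $M_r$ are convex, and for small $r$ they contain a fixed ball. Hence \eqref{interp} holds on them with a uniform constant. Take a defining function of $M$ with positive definite Hessian. Its derivative along a chord is at least $cl$ in absolute value at the endpoints. By the implicit function theorem, $|Dt_-|\le C/l$ and $|D^2t_-|\le C/l^3$. Thus $\|V\|_{C^2(M_r)}\le C\eta r^{-3}$. From \eqref{two}, \eqref{interp} and \eqref{room} we deduce
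\[
\|V_2\|_{H^1(M_{r_j})}\le C\eta^{1+10\gamma}r_j^{-12/5}\le C\eta^{1+\gamma}=o(\eps).
\]
Together with \eqref{V1}, this bounds the second term.

On $\Omega\setminus M$ we have $f=0$ and, by \eqref{lin}, $V=O(\eta^2)$. So $V_1+\mathcal Kf=V-V_2$ is $O(\eta^{1+50\gamma})$ in $L^2(\Omega\setminus M)$. By \eqref{two} and \eqref{interp}, it is $o(\eps)$ in $H^1(\Omega\setminus M)$. Now \eqref{V1} bounds the third term, and the claim is proved.

\medskip\noindent{\em Step 3: the limit of the quadratic term.}
We show that, for almost every $p$ with $|p|<1$,
\begin{equation}\label{limQ}
\frac2{\eps^2}\int Q(y,p)\,dy\longrightarrow\mathcal W(p):=\int\rho(x)\,|b_p(\theta)F|^2_{g_0}\,d\mu .
\end{equation}
For each $x\in\partial M$, the set of $p$ such that $q\in T_x\partial M$ is negligible. By Fubini's theorem, for almost every $p$ the measure $\mu$ gives no mass to $\{x\in\partial M:q\in T_x\partial M\}$. We fix such a $p$. The compact sets $\overline{M\setminus M_r}$ decrease to this set as $r\to0$, so Theorem \ref{t:H} yields
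\begin{equation}\label{glance}
\lim_{r\to0}\ \limsup_{j\to\infty}\ \eps^{-2}\|\tilde B\|^2_{L^2(M\setminus M_r)}=0 .
\end{equation}

By \eqref{Q} and \eqref{room}, the chords with $l<r_j$ contribute $O(\eta^{2+2\gamma})=o(\eps^2)$ to $\int Q\,dy$. On the others we use \eqref{P}, \eqref{claim} and the fact that $\mathcal N^{1/2}$ is a bounded seminorm. We obtain
\[
\int Q\,dy=\int_{\{l\ge r_j\}}\kappa\Big(\int_J\frac{\tilde B(q)^2}{2\rho\kappa^3}\,dt+\mathcal N(\Lambda\tilde B)\Big)dy+o(\eps^2).
\]

Now $\tilde B=q\cdot DW$, where $\hat W=\beta b_p\hat f/(i\xi\cdot q)$. This symbol is bounded and tends to zero at infinity, so $\|W\|_{L^2}=o(\eps)$. Fix $r>0$. On a chord with $l\ge r$, an integration by parts gives
\[
\|\Lambda\tilde B\|_*^2\le C\max_J|W|^2\le C_r\int_J\big(|W|^2+|W||\tilde B|\big)\,dt .
\]
Therefore $\int_{\{l\ge r\}}\|\Lambda\tilde B\|_*^2\,dy=o(\eps^2)$. We apply Lemma \ref{l:loc} and \eqref{alg} on these chords, and the bound $\mathcal N(P)\le C\|P\|^2_{L^2}$ on the remaining ones. The result is
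\[
\Big|2\int Q\,dy-\int_M\rho|\tilde B|_{g_0}^2\,dx\Big|\le C\|\tilde B\|^2_{L^2(M\setminus M_r)}+o(\eps^2),
\]
with $C$ independent of $r$. By \eqref{glance}, the left-hand side is $o(\eps^2)$. Finally, by \eqref{claim}, we may replace the characteristic function of $M$ in the second integral by a cutoff function equal to one on $M$. Then \eqref{limQ} follows from Theorem \ref{t:H}.

\medskip\noindent{\em Step 4: conclusion.}
We integrate \eqref{exp} in $y$ and divide by $\eps^2$. Both $\delta(g_0+h)$ and $\eta^3$ are $o(\eps^2)$. Hence, for almost every $p$ with $|p|<1$,
\[
\mathcal W(p)=\lim_{j\to\infty}\eps_j^{-2}\int_Mf_j(q,q)\,dx .
\]
The functions on the right are polynomials in $p$ of degree at most two. Since $\mathcal W$ is continuous, it is such a polynomial too.

Let us examine the integrand of $\mathcal W$. Where $F^s=0$, we have $b_pF=(\theta\cdot q)u$, which is affine in $p$. Where $F^s\ne0$, we have $\chi=1$ almost everywhere by \eqref{mu}. There $|\tau|\ge\frac32|\zeta|$ and
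\[
b_pF=Fq-\frac{F(q,q)}{2\,\theta\cdot q}\,\theta .
\]
Let $\theta^\sharp=g_0(x)^{-1}\theta$, let $\Pi$ be the projection onto $\theta^\perp$ along $\theta^\sharp$, and let $\tilde F=F(\Pi\,\cdot,\Pi\,\cdot)$. Then $F=\tilde F+\theta\otimes\tilde u+\tilde u\otimes\theta$ for some $\tilde u$, so that
\[
b_pF=\tilde Fq+(\theta\cdot q)\tilde u-\frac{\tilde F(q,q)}{2\,\theta\cdot q}\,\theta .
\]
The covector $\tilde Fq$ is $g_0$-orthogonal to $\theta$, because $\tilde F\theta^\sharp=0$. Thus, up to a polynomial in $p$ of degree at most two with bounded coefficients,
\[
|b_pF|_{g_0}^2=\frac{|\theta|^2_{g_0}\,|\tilde F(q,q)|^2}{4(\theta\cdot q)^2}
=\frac{|\theta|_{g_0}^2}{4\tau^2}\,\frac{|R(p-\ell e)|^2}{\ell^2}.
\]
Here $c=-\zeta/\tau$ and $\ell=1-c\cdot p$, the vector $e$ is the $y$-component of $\tau\theta^\sharp/(\theta\cdot\theta^\sharp)$, and $R(z)$ is the value of the quadratic form $F$ at $(c\cdot z,z)\in\theta^\perp$. The triples $(c,e,R)$ are bounded, and $R\ne0$ because $F^s\ne0$.

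Let $\nu$ be the image, under $(x,\theta,F)\mapsto(c,e,R)$, of the measure $\rho|\theta|_{g_0}^2\tau^{-2}\mu$ restricted to $\{F^s\ne0\}$. Lemma \ref{l:pos} shows that $\nu=0$. This contradicts the second property in \eqref{mu}, and Theorem \ref{t:stab} is proved. \qed

\section{An example with no better exponent}\label{s:ex}

Let $M$ be the unit ball and let $g_0=g_e$. Let $\Gamma$ be a small neighbourhood of the point $(-1,0)$ or, in case (b), take a narrow cone around the $t$-axis. Fix $\varphi\in C_c^\infty(B_{1/4})$ with $\varphi=1$ near the origin. Given $m\ge2$, choose $K>m$ and consider, as $\lambda\to\infty$,
\[
g_\lambda=g_e+\lambda^{-K}\varphi(x)\cos(\lambda t)\,dy_1^2 .
\]
These metrics have the following properties.
\begin{itemize}
\item They converge to $g_e$ in $C^m$, and $\eta\le C\lambda^{2-K}$.
\item At the origin, the sectional curvature of the $(t,y_1)$-plane is asymptotic to $\frac12\lambda^{2-K}$.
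\item The measured chords which meet the support of $\varphi$ are uniformly transversal to the hyperplanes $\{t={\rm const}\}$. Integrating by parts, we see that the linear term in \eqref{exp} is $O(\lambda^{-N})$ for every $N$.
\end{itemize}
Hence no power of the linearized data controls the curvature. On the other hand, Proposition \ref{p:exp} applies to every chord after a rotation, and it gives $\delta(g_\lambda)\le C\lambda^{4-2K}$. So \eqref{curv} forces $\vartheta\le1/2$, whatever the value of $m$. By interpolation, the exponent in Theorem \ref{t:stab} cannot be increased either.

\section{Proof of Theorem \ref{t:inv}}

For parallel beams in a flat background, the role of Lemma \ref{l:pos} can be played by an exact identity of order four. In this section and the next we work with coordinates $(T,Y)\in\R\times\R^{n-1}$, and $\nabla$, ${\rm div}$ refer to the variables $Y$.

\begin{lemma}\label{l:four}
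Let $\mathcal C$ be either the cylinder $\{|T|\le2,\ |Y|\le2\}$ or the quotient of $\R^n$ by a lattice. Let $g$ be a metric on $\mathcal C$ with $g^{-1}=\partial_T^2+a^{ij}\partial_{Y_i}\partial_{Y_j}$. Assume that there is a smooth function $v=v_2+v_3+v_4$ vanishing on $\partial\mathcal C$, where $v_i(T,Y,\cdot)$ is a homogeneous polynomial of degree $i$ in $p$, such that
\begin{equation}\label{eik}
|dT+p\cdot dY+dv|_g^2=1+|p|^2+O(|p|^5).
\end{equation}
If $|a-I|$ is smaller than a constant depending only on $n$, then $a\equiv I$.
\end{lemma}

\begin{proof}
Set $h=a-I$. The terms of degree two, three and four in \eqref{eik} give
\begin{gather*}
2\partial_Tv_2=-h(p,p),\qquad\partial_Tv_3=-a(p,\nabla v_2),\\
2\partial_Tv_4+2a(p,\nabla v_3)+(\partial_Tv_2)^2+a(\nabla v_2,\nabla v_2)=0 .
\end{gather*}
We integrate the last equation over $\mathcal C$ with respect to $dT\,dY$. The integrals of $\partial_Tv_4$ and of $p\cdot\nabla v_3$ vanish. Since $hp=-\partial_T\partial_pv_2$, two integrations by parts give
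\[
\int h(p,\nabla v_3)=-\int({\rm div}\,\partial_pv_2)\,\partial_Tv_3=\int({\rm div}\,\partial_pv_2)\,a(p,\nabla v_2).
\]
Therefore, for every $p$,
\begin{equation}\label{id}
\int_{\mathcal C}\Big(\frac14h(p,p)^2+a(\nabla v_2,\nabla v_2)+2({\rm div}\,\partial_pv_2)\,a(p,\nabla v_2)\Big)=0 .
\end{equation}
Write $\partial_{Y_k}v_2=\frac12\sum S_{ijk}p_ip_j$, with $S$ symmetric in $i,j$. Set $r_k=\sum_iS_{iik}$ and $s_i=\sum_kS_{ikk}$, so that ${\rm div}\,\partial_pv_2=s\cdot p$. At each point of $\mathcal C$, the Gaussian mean of the last two terms in \eqref{id} is a quadratic form in $S$, depending linearly on $a$. For $a=I$ it is
\[
\frac14|r|^2+\frac12|S|^2+2|s|^2+s\cdot r=\frac12|S|^2+\Big|s+\frac r2\Big|^2+|s|^2 .
\]
This form is positive definite, and it remains so for $a$ close to $I$. Then \eqref{id} gives $\int\E\,h(p,p)^2\le0$, that is, $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inv}]
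Consider the compact set
\[
Z=\{\omega\in S^{n-1}:\ d_\omega(x)=x\cdot\omega\ \text{ whenever }x\cdot\omega>1\}.
\]
We first show that $\omega\in Z$ if $\omega$ is invisible or if $d_\omega$ has no singular points. We have $d_\omega(x)=x\cdot\omega$ when $x\cdot\omega=2$ and $|x|$ is large. So it suffices to prove that $Dd_\omega=\omega$ almost everywhere in $\{x\cdot\omega>1\}$. At a point of differentiability, $Dd_\omega$ is the final velocity of a minimizer, and this settles the case of an invisible direction.

Suppose that $d_\omega$ has no singular points. Being locally semiconcave, it is of class $C^1$, see \cite{CS}. Through any $x$ with $x\cdot\omega>1$ there passes an integral curve of its gradient, issuing from $\{z\cdot\omega=-3\}$ and defined for all later times. Along this curve $d_\omega$ grows at unit rate, so the curve is a minimizing geodesic. A geodesic which leaves the unit ball never returns to it. Hence the curve is a straight half-line after $x$. Since $d_\omega(z)-z\cdot\omega$ is bounded, the direction of this half-line is $\omega$, as required.

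It remains to show that, near each $\omega_0\in Z$, the set $Z$ lies in finitely many smooth hypersurfaces. We may assume $\omega_0=(1,0)$. For $\eps_n$ small, the geodesic flow of $g$ is $C^1$-close to the Euclidean one for times up to $10$. So exactly one geodesic of length at most $10$, issuing from $\{z\cdot\omega=-3\}$ with velocity $\omega$, reaches each point of the ball $B_3$, and it depends smoothly on the point and on $\omega$. Therefore
\[
u(x,p)=|q|\,d_{q/|q|}(x),\qquad q=(1,p),
\]
is smooth for $x\in\mathcal C=\{|t|\le2,\ |y|\le2\}$ and $p$ small. It satisfies $|d_xu|_g^2=1+|p|^2$, and $D_xu$ is $C^1$-close to $q$ as a function of $(x,p)$. On the bottom and on the side of $\mathcal C$ we have $u=x\cdot q$, since the straight rays reaching these points miss the unit ball. On the top, consider the time delay
\[
\phi(y,p)=u((2,y),p)-2-y\cdot p,\qquad|y|\le2,
\]
which vanishes when $q/|q|\in Z$.

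Suppose that $\partial_p^\alpha\phi(y,0)=0$ for all $y$ and all $|\alpha|\le4$. The map $(T,Y)=(u,\partial_pu)|_{p=0}$ is then the identity on $\partial\mathcal C$, and its differential is close to $I$. Hence it is a diffeomorphism of $\mathcal C$. The eikonal equation gives $|dT|_g=1$ and $\langle dT,dY_i\rangle_g=0$, and the matrix $a^{ij}=\langle dY_i,dY_j\rangle_g$ is close to $I$. Let $v$ be the Taylor polynomial of degree four of $u-T-p\cdot Y$ at $p=0$. It vanishes on $\partial\mathcal C$ and satisfies \eqref{eik}. By Lemma \ref{l:four}, $g$ is flat, contrary to our assumption.

So there is $y$ such that $\phi(y,\cdot)$ has a nonzero derivative of order at most four at $p=0$. Near the origin, every zero of $\phi(y,\cdot)$ then belongs to one of the smooth hypersurfaces
\[
\{p:\ \partial_p^\alpha\phi(y,p)=0,\ D_p\partial_p^\alpha\phi(y,p)\ne0\},\qquad|\alpha|\le3 .
\]
This completes the proof.
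\end{proof}

\section{The periodic case}

Let $g$ be a metric on $\mathbb T^n=\R^n/\Z^n$. The counterpart of the boundary distance is the {\em stable norm}
\[
\|X\|=\lim_{s\to\infty}s^{-1}d_g(0,sX),\qquad X\in\R^n,
\]
where the distance is taken in the universal cover. It is determined by the lengths of the shortest closed geodesics in each homotopy class. Its dual norm is (see \cite[Chapter 4]{Gr2})
\[
\|\xi\|^*=\inf_{v\in C^\infty(\mathbb T^n)}\max|\xi+dv|_g .
\]
Bangert \cite{Ba} proved that a two-dimensional torus with Euclidean stable norm is flat. We obtain a local version of this result in every dimension, which needs only a narrow cone of directions.

\begin{theorem}\label{t:torus}
Let $g_0$ be a constant metric on $\mathbb T^n$ and let $\mathcal U\subset\R^n$ be a nonempty open cone. There exist $m$ and $\eps_0>0$ with the following property. If $g$ is smooth, $\|g-g_0\|_{C^m}\le\eps_0$, and the stable norm of $g$ coincides on $\mathcal U$ with some Euclidean norm, then $g$ is flat.
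\end{theorem}

\begin{proof}
Fix a Diophantine vector $X\in\mathcal U$. We use the KAM theorem in the following form, see \cite{SZ}. There is $m$ such that, for smooth $g$ sufficiently close to $g_0$ in $C^m$, there exists a smooth diffeomorphism $\Phi$ of $\mathbb T^n$ for which all the curves $s\mapsto\Phi(x+sX)$ are geodesics. Moreover, $\Phi$ tends to the identity in $C^1$ as $g\to g_0$.

We replace $g$ by $\Phi^*g$, which has the same stable norm and is uniformly close to $g_0$. The orbits of $X$ are now dense geodesics. Hence $|X|_g$ is constant, and we rescale $X$ so that $|X|_g=1$. The form $\alpha=g(X,\cdot)$ is invariant under the flow of $X$, so it has constant coefficients. Choose linear coordinates $(T,Y)$ with $dT=\alpha$ and $\partial_T=X$. Then $g^{-1}=\partial_T^2+a^{ij}\partial_{Y_i}\partial_{Y_j}$. After a linear change of $Y$, the matrix $a$ has mean value $I$ and is uniformly close to $I$.

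We now construct approximate correctors, as is customary in perturbation theory, see e.g.\ \cite{Go}. Since $X$ is Diophantine, the equation $\partial_Tv=\varphi$ has a smooth solution for every smooth $\varphi$ of mean zero. Solving degree by degree, we find $v=v_2+v_3+v_4$ and homogeneous polynomials $c_3,c_4$ of degrees three and four, with constant coefficients, such that
\[
|dT+p\cdot dY+dv|_g^2=1+|p|^2+c_3(p)+c_4(p)+O(|p|^5).
\]
For any $v$ we have $\min|\xi+dv|_g\le\|\xi\|^*\le\max|\xi+dv|_g$. Indeed, for any competitor $v'$, the differentials $dv$ and $dv'$ agree at a maximum point of $v-v'$. Hence
\begin{equation}\label{dual}
\big(\|dT+p\cdot dY\|^*\big)^2=1+|p|^2+c_3(p)+c_4(p)+O(|p|^5).
\end{equation}
In particular $\|\alpha\|^*=1$. Since $\alpha(X)=1$ and $\|X\|\le1$, the form $\alpha$ is the differential of the stable norm at $X$. The stable norm is Euclidean near $X$, so its dual is Euclidean near $\alpha$. The left-hand side of \eqref{dual} is therefore a polynomial of degree two for small $p$, and $c_3=c_4=0$. Lemma \ref{l:four} now shows that $g$ is flat.
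\end{proof}

\end{document}
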